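\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
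\newtheorem*{fmainthm}{First Main Theorem}
\newtheorem*{smainthm}{Second Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Calabi--Yau Manifolds of Picard Rank One\\ Without Maximal Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every sufficiently large dimension there is a simply connected Calabi--Yau manifold of Picard rank one which has no large complex structure limit. Our examples are very ample anticanonical divisors in smooth Fano varieties of Picard rank one. We also show that the resulting pairs have no log Calabi--Yau degeneration of maximal intersection. In particular, they do not degenerate to toric pairs or to unions of toric pairs.
\end{abstract}

\section*{Introduction}

Most geometric constructions of mirrors begin with a degeneration. For a Calabi--Yau manifold $D$ one needs a \emph{maximal degeneration}, or large complex structure limit: a family whose monodromy on $H^{n}(D)$, $n=\dim D$, has a Jordan block of size $n+1$. For a Fano variety $X$ one uses a degeneration to a toric variety, a degeneration to a union of toric varieties \cite{GS}, or an anticanonical divisor of maximal intersection. When $-K_X$ is very ample, each of these produces a maximal degeneration of the anticanonical divisors of $X$. Thus all of these constructions depend on the question whether such a degeneration exists.

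Varieties of Picard rank one are the basic case of this question, and the evidence there has been positive. Ilten, Lewis, and Przyjalkowski \cite{ILP} constructed toric degenerations, with matching Laurent polynomials, for all smooth Fano threefolds of Picard rank one and for smooth Fano complete intersections of Cartier divisors in weighted projective spaces. Przyjalkowski has conjectured that such toric Landau--Ginzburg models always exist, see \cite{Prz13,Prz18}. For maximal degenerations of Calabi--Yau complete intersections, see \cite{LTY}. Our first main result is that the answer is nevertheless negative.

\begin{fmainthm}[Theorem \ref{thm:main}]
For every sufficiently large $n$ there is a simply connected Calabi--Yau manifold $D$ of dimension $n$, with $\Pic D=\ZZ$ and $h^{p,0}(D)=0$ for $0<p<n$, no deformation of which has a maximal degeneration. It is a very ample anticanonical divisor in a smooth Fano variety $X$ with $\Pic X=\ZZ$.
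\end{fmainthm}

The variety $D$ is the zero locus of a section of an ample vector bundle on a moduli space of Kronecker modules. Neither $D$ nor $X$ has a nontrivial contraction. We find a fibration on the level of Hodge structures instead: the volume of the holomorphic form of $D$ is the total mass of a measure on $\CC^4$ with plurisubharmonic weight. In a maximal degeneration this measure would have to concentrate along finitely many lines. The bundle is chosen so that the measure is invariant under an extension of the symmetric group $\mathfrak S_5$, and H\"ormander's estimate then shows that it cannot concentrate.

The consequences for $X$ are as follows.

\begin{smainthm}[Theorem \ref{thm:second}]
The pair $(X,D)$ has no log Calabi--Yau degeneration of maximal intersection. In particular, it has no toric degeneration in the sense of Gross and Siebert, $X$ has no anticanonical divisor of maximal intersection, and no deformation of $X$ degenerates to a normal toric variety.
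\end{smainthm}

Non-rigid Calabi--Yau threefolds without maximal degenerations were found by J.\,C.\,Rohde \cite{Roh}, A.\,Garbagnati and B.\,van Geemen \cite{GvG}, and S.\,Cynk and D.\,van Straten \cite{CvS}. They are resolutions of quotients or of double covers, with few moduli and large Picard rank. We know of no earlier simply connected example of Picard rank one. Anticanonical divisors of maximal intersection are studied in \cite{Mor,ALP}.

Several of our ideas come from elsewhere. The fibration is suggested by the hybrid phases of E.\,Witten's gauged linear sigma model \cite{Wit}, and Proposition \ref{prop:measure} is an analogue for it of the canonical bundle formula. The group $\mathfrak S_5$ comes from a prehomogeneous vector space of Sato and Kimura \cite{SK,WY}. Lemma \ref{lem:hormander} is an analytic form of the familiar use of Nadel vanishing to bound orbits of isolated log canonical centers. It is also related to the valuative independence of Y.\,Li \cite{Li} and of H.\,Blum and Y.\,Liu \cite{BL}.

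In Section \ref{sec:prelim} we recall the Hodge theory we need and prove some general lemmas. Section \ref{sec:zero} contains the construction of $X$ and $D$ and of the measure on $\CC^4$. We prove the first main theorem in Section \ref{sec:main} and the second in Section \ref{sec:fano}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Maximal Degenerations}
We work over $\CC$. Two smooth projective varieties are \emph{deformations} of each other if they are connected by a chain of smooth projective families. Throughout, $(C,0)$ denotes a pointed smooth algebraic curve, which we shrink freely, and $t$ is a coordinate at $0$. An \emph{arc} in a variety $T$ is a morphism $C\setminus\{0\}\to T$.

\begin{defn}
Let $D$ be a Calabi--Yau manifold of dimension $n$. A \emph{maximal degeneration} of $D$ is a smooth projective family of deformations of $D$ over $C\setminus\{0\}$ whose monodromy around $0$ has a Jordan block of size $n+1$ on $H^n$.
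\end{defn}

\begin{lemma}\label{lem:arc}
Let $T'\to T$ be a dominant morphism to a smooth irreducible variety carrying a local system. If an arc in $T$ has monodromy $\gamma$, then some arc in $T'$ has monodromy conjugate to a positive power of $\gamma$.
\end{lemma}
\begin{proof}
Take a simple normal crossing compactification of $T$, and \'etale coordinates $u_j$ adapted to the boundary at the limit point of the arc. The conjugacy class of $\gamma$ depends only on the orders of contact $m_j$ with the boundary components. Put $m_j=1$ for the other coordinates. For general $c_j$, the arc $u_j=c_jt^{m_j}$ has its generic point in the image of $T'$. It therefore lifts to $T'$ after a finite base change.
\end{proof}

\subsection{Variations of Hodge Structures}\label{subsec:hodge}
All our variations are defined over $\QQ$ and are of geometric origin. We use Saito's mixed Hodge modules \cite{Sai90}, and index their Hodge filtrations decreasingly, as for variations. A simple subquotient is called a \emph{constituent}. If $\cV$ has weight $w$ and $F^{p+1}\cV=0\ne F^p\cV$, we call $F^p\cV$ the \emph{top piece} and $2p-w$ the \emph{level}. If the top piece has rank one, then the metrics induced on it by any two polarizations are proportional, since the polarizations differ by a flat endomorphism. We use the following three facts.

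\medskip\noindent\textbf{(H1) Norm estimates} \cite{Sch}. Let $\cV$ be a polarized variation of level $\ell$ on the complement of a simple normal crossing divisor $\prod u_j=0$. Assume that its top piece is generated by a nowhere vanishing algebraic section $s$. Then $-\log\|s\|^2$ is plurisubharmonic. There are rational numbers $a_j$, attached to the components of the divisor, such that locally
$$
\|s\|^2=h\prod|u_j|^{2a_j},\qquad h\lesssim\Big(1+\sum\big|\log|u_j|\big|\Big)^{\ell},
$$
and $h\gtrsim1$ near a general point of each component. On a curve, $h\asymp|\log|t||^m$ for an integer $m$, and $m=\ell$ if and only if the monodromy has a Jordan block of size $\ell+1$. No larger Jordan blocks occur.

\medskip\noindent\textbf{(H2) Square integrable sections} \cite{Sai91,SY,CKS,KK,SS}. Let $\cV$ be a polarized variation on a dense open subset of a smooth variety $S$, with $F^{p+1}\cV=0$. Then $F^p\IC(\cV)$ is the sheaf of sections of $F^p\cV$ which are locally square integrable on $S$. If $S$ is projective of dimension $m$, then
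$$
F^{p+m}IH^m(S,\cV)=H^0(S,\omega_S\otimes F^p\IC(\cV)),
$$
and on this space the intersection pairing is a constant multiple of the $L^2$ product.

\medskip\noindent\textbf{(H3) The Radon transform} \cite{Bry}, \cite[Chapter IV]{KW}. Let $\PP$ and $\check\PP$ be dual projective spaces, let $O\subset\PP\times\check\PP$ be the complement of the incidence divisor, and let $S$ be a variety. Denote the projections from $S\times O$ to $S\times\PP$ and $S\times\check\PP$ by $q$ and $\check q$, and put
$$
\Phi(\cK)=\check q_*q^*\cK[\dim\PP].
$$
All functors are derived. The functor $\Phi$ commutes with direct images in $S$. Call a complex \emph{negligible} if the constituents of its perverse cohomology are pulled back from $S$. Modulo negligible objects, $\Phi$ is a $t$-exact equivalence. It agrees modulo such objects with $\Rad(-1)$, where $\Rad$ is defined in the same way using the incidence divisor. In particular, if $\cK$ is simple and not negligible, then $\Phi(\cK)$ has exactly one non-negligible constituent $\cK'$. It lies in degree zero and is a summand of the semisimple complex $\Rad(\cK)(-1)$.

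\medskip
The next lemma concerns families of quasi-homogeneous polynomials with arbitrary singularities. Let $S$ be smooth and irreducible. Let $\Aff\to S$ be a morphism with a fiberwise $\CC^*$-action which, locally on $S$, is $S\times\CC^{e+1}$ with positive weights $w_0,\ldots,w_e$. Let $\Omega$ be a nowhere vanishing relative $(e+1)$-form, and let $W\neq0$ be a regular function of weight $d$. We assume that
$$
w_0+\ldots+w_e=rd\qquad\text{for an integer } r\le e.
$$
Put $U=\{W\ne0\}/\CC^*$. Let $\cH$ be the variation of mixed Hodge structures $H^e(U_s)$, defined on a dense open subset of $S$. Let $\xi$ be the class of the contraction of $\Omega/W^r$ with the Euler vector field.

\begin{lemma}\label{lem:pole}
Put $p=e-r+1$. Then $F^{p+1}\cH=0$. If $F^p\cH\neq0$, then it is generically spanned by $\xi$. In this case $-\log\|\xi\|^2$ extends to a plurisubharmonic function on $S$, the norm being taken in the unique constituent $\cV$ of $\cH$ with $F^p\cV\ne0$.
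\end{lemma}
\begin{proof}
We work locally on $S$. Let $\cM$ be the zeroth cohomology of the direct image of $\QQ_U[\dim U]$. This is a mixed Hodge module extending $\cH$. The substitution $z_j=u_j^{w_j}$ presents $U$ as a finite quotient of the complement of a divisor of degree $d$ in $S\times\PP^e$. On meromorphic functions with poles along this divisor, the Hodge filtration is contained in the pole order filtration \cite{DD}, \cite[Proposition 0.9]{Sai93}. By Bott vanishing on $\PP^e$, every local section of $F^{e-m+1}\cM$ is therefore the class of an invariant relative $e$-form with a pole of order $m$. Such a form is the contraction of $g\Omega/W^m$, where $g$ is regular of weight $(m-r)d$. Hence
$$
F^{p+1}\cM=0,\qquad F^p\cM\subset\cO_S\cdot\xi.
$$
This proves the first two claims.

The module $\IC(\cV)$ is a subquotient of $\cM$. By strictness, each local section of $F^p\IC(\cV)$ is a regular multiple of $\xi$. Near a general point of a prime divisor $u=0$ of $S$, write $\|\xi\|^2=h|u|^{2a}$ as in (H1). If $a>0$, then $\xi/u$ is square integrable, and by (H2) it lies in $F^p\IC(\cV)$. This is impossible. Thus $a\le0$, and $-\log\|\xi\|^2$ is bounded above near that point. This function therefore extends plurisubharmonically outside a subset of codimension two, and then to all of $S$.
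\end{proof}

\subsection{Invariant Plurisubharmonic Weights}
Let $\lambda$ be Lebesgue measure on $\CC^4$. Fix a finite group $\Gamma$ acting linearly on $\CC^4$. We call a finite measure $e^{-\psi}\lambda$ \emph{admissible} if $\psi$ is plurisubharmonic, $\Gamma$-invariant, and satisfies
\begin{equation}\label{eq:growth}
\psi(z)\le\kappa\log(1+|z|^2)+O(1)\qquad\text{for some }\kappa<5.
\end{equation}

\begin{lemma}\label{lem:hormander}
Assume that some element of $\Gamma$ acts by a scalar $\zeta\ne1$, and that every $\Gamma$-orbit in $\PP^3$ has at least five points. Then the images on $\PP^3$ of a sequence of admissible probability measures cannot converge to a finitely supported measure.
\end{lemma}
\begin{proof}
Suppose that the images $\bar\mu_m$ of $e^{-\psi_m}\lambda$ have such a limit. It is $\Gamma$-invariant, so it has at least five atoms $p_1,\ldots,p_5$. Choose smooth functions $\theta_1,\ldots,\theta_5$ on $\PP^3$ with disjoint supports, such that $\theta_j=1$ near $p_j$ and the support of $\theta_j$ contains no other atom. Choose linear forms $x_j$ not vanishing at $p_j$. In the Hilbert space
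$$
L^2_m=L^2(\CC^4,|z|^{-2}e^{-\psi_m}\lambda)
$$
the five functions $\theta_jx_j$ are orthogonal, and their norms tend to positive limits as $m\to\infty$.

We use H\"ormander's theorem in the following form \cite{Blo}. If $\Psi$ is plurisubharmonic on $\CC^4$, and $\alpha$ is a $\bar\partial$-closed $(0,1)$-form with $\sqrt{-1}\,\bar\alpha\wedge\alpha\le H\sqrt{-1}\,\partial\bar\partial\Psi$ for a locally bounded function $H\geq 0$, then $\alpha=\bar\partial v$ with $\int|v|^2e^{-\Psi}\le\int He^{-\Psi}$. Take $\Psi=\psi_m+\log|z|^2$ and $\alpha=x_j\bar\partial\theta_j$. Since $\sqrt{-1}\,\partial\bar\partial\log|z|^2$ is the Fubini--Study form, we may take for $H$ a fixed multiple of $|z|^2$ over the support of $d\theta_j$, and zero elsewhere. We obtain $v_{j,m}$ with
$$
\|v_{j,m}\|^2_{L^2_m}\lesssim\bar\mu_m(\operatorname{supp}d\theta_j)\longrightarrow0.
$$

The functions $\theta_jx_j-v_{j,m}$ are entire and lie in $L^2_m$. By \eqref{eq:growth} they are polynomials of degree at most one. The substitution $z\mapsto\zeta z$ is unitary on $L^2_m$. Orthogonal projection to its $\zeta$-eigenspace fixes $\theta_jx_j$ and kills constants. So each $\theta_jx_j$ lies within distance $o(1)$ of a linear form. For large $m$ the Gram matrix of these five linear forms is nondegenerate. This is absurd, since there are only four variables.
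\end{proof}

\section{Zero Loci in Kronecker Moduli Spaces}\label{sec:zero}

\subsection{The Varieties $X$ and $D$}
Let $A=\CC^5$, $B=\CC^6$, and $N\ge61$. The group
$$
G=\{(g,h)\in\GL(A)\times\GL(B)\ |\ \det g=\det h\}
$$
acts on $V=\Hom(B,A)^{\oplus N}$. It is a complement to the diagonal scalars in $\GL(A)\times\GL(B)$, and its characters are the powers of $\chi=\det g$. A point $x\in V$ is \emph{stable} if $6\dim A_1>5\dim B_1$ for every nonzero proper subrepresentation $B_1\to A_1$. By \cite{Kin}, $G$ acts freely on the stable locus $V^s$, and $M=V^s/G$ is smooth and projective of dimension $30N-60$.

The complement of $V^s$ has codimension at least $N-15$. Indeed, a destabilizing pair $(B_1,A_1)$ imposes at least $N$ linear conditions and depends on at most $15$ parameters. A $G$-module $Q$ thus gives a bundle $\cQ$ on $M$ whose sections are the equivariant polynomial maps $V\to Q$. The character $\chi$ gives the ample generator $\cO(1)$ of $\Pic M$. The tangent bundle of $M$ is the quotient of the bundles given by $V$ and $\operatorname{Lie}G$, so $\omega_M=\cO(-N)$. By local cohomology,
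\begin{equation}\label{eq:vanish}
H^j(M,\cQ)=\big(H^j(V^s,\cO)\otimes Q\big)^G=0\qquad\text{for }0<j<N-16.
\end{equation}

\begin{lemma}\label{lem:uniform}
If $\cQ$ is globally generated for $N=61$, then it is so for all $N\ge61$. The same holds for very ampleness of $\cO(m)$.
\end{lemma}
\begin{proof}
Stability depends only on the span of the components of $x$. So a stable tuple has a stable subtuple of length $30$, and the first claim follows by pulling back sections. Given two stable tuples in different orbits, choose $60$ indices on which both are stable. If the two subtuples are conjugate, they are so by a unique element of $G$, and one more index separates them. A nonzero tangent vector is treated in the same way.
\end{proof}

For positive integers $i,k$ and nonnegative integers $\alpha,\beta$, let $R=R_0\oplus R_1\oplus R_2\oplus R_3$, where
\begin{align*}
R_0&=B^{\oplus2}\otimes\chi^{-k},\\
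R_1&=\textstyle\bigwedge^2A\otimes B\otimes\Sym^{12}(\bigwedge^4B)\otimes\chi^{-k-8},\\
R_2&=\textstyle B\otimes\Sym^{658}(\bigwedge^4B)\otimes\chi^{-k-418},\\
R_3&=(\chi^{-i})^{\oplus(1+\alpha)}\oplus(\chi^{-i-1})^{\oplus\beta}.
\end{align*}
Let $E$ be the bundle given by the dual module $R^*$, and let $r$ be its rank. Choose $i_0$ with $\cO(i_0)$ very ample for $N=61$. Then choose $i$, and then $k\ge i+30$, so that $E(-3i_0)$ is globally generated for $N=61$. These choices do not depend on $\alpha$ and $\beta$. Finally, we \emph{define} $N$ by
$$
\det R=\chi^{-N}.
$$
The central element $(\tau^6,\tau^5)$ has $\chi=\tau^{30}$, and acts on $R_0,R_1,R_2$ with weights at most $625-30k$. Each of these modules therefore contributes at least nine times its dimension to $N$, so $N>r+61$. By Lemma \ref{lem:uniform}, $E$ is very ample and its sections generate $3$-jets at every point.

Write $E=E'\oplus\cO(i)$ and $\Lambda=H^0(M,E)$. For $f\in\Lambda$, let $D_f$ be its zero locus. Let $D=D_f$ for a general $f$, and let $X\supset D$ be the zero locus of the $E'$-component of $f$.

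\begin{prop}\label{prop:basic}
The variety $X$ is smooth and Fano, $-K_X=\cO(i)$ is very ample, and $\Pic X=\ZZ$. The divisor $D\in|-K_X|$ is smooth and simply connected, of dimension $n=30N-60-r$, with $\Pic D=\ZZ$ and $h^{p,0}(D)=0$ for $0<p<n$. All sufficiently large $n$ occur. Every small deformation of $X$ or $D$ is obtained by deforming its defining section.
\end{prop}
\begin{proof}
The first two sentences follow from Bertini's theorem, adjunction, and Sommese's Lefschetz theorem for ample bundles \cite[Theorem 7.1.1]{Laz}. Simple connectedness passes from the Fano variety $X$ to its ample divisor $D$. Raising $\alpha$ or $\beta$ by one raises $n$ by $30i-1$ or $30i+29$, and these numbers are coprime.

Let $Z$ be $X$ or $D$. The Koszul complex and \eqref{eq:vanish} show that, for every $G$-module $Q$, the map $H^0(M,\cQ)\to H^0(Z,\cQ)$ is onto and $H^1(Z,\cQ)=H^2(Z,\cQ)=0$. Hence $H^1(Z,T_M)=0$, and all sections of the normal bundle of $Z$ extend to $M$. The Kodaira--Spencer map of the family of zero loci is therefore surjective.
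\end{proof}

\begin{remark}\label{rem:hilb}
Let $Z$ be $X$ or $D$, embedded by a sufficiently divisible multiple of $\cO(1)$. In the Hilbert scheme, consider the open set of smooth linearly normal varieties whose hyperplane bundle has no higher cohomology. Let $\Hilb_Z$ be its connected component containing $Z$. Any given projective family of deformations of $Z$ is locally induced from $\Hilb_Z$ for a suitable multiple. Fano and Calabi--Yau manifolds are unobstructed and $H^2(Z,\cO)=0$, so $\Hilb_Z$ is smooth and irreducible. By Proposition \ref{prop:basic}, a dense open subset of it parametrizes varieties isomorphic to our zero loci.
\end{remark}

\subsection{A Family of Quasi-Homogeneous Polynomials}
Each $f\in\Lambda$ is an equivariant map $V\to R^*$. It defines a $G$-invariant function
$$
W_f(x,P)=\langle P,f(x)\rangle
$$
on $V\oplus R$. Let $\bP\subset\PP=\PP(\Lambda^*)$ be the projective bundle of $E$. Its points are the classes of pairs $(x,P)$ with $x$ stable and $P\neq0$, and $W_f$ cuts out the hyperplane section $\bP\cap H_f$. Its dimension is $\nu=n+2r-1$.

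Write $B=B'\oplus B''$ with $\dim B'=4$ and $\dim B''=2$. Let $\rho\colon\CC^*\to G$ act on $A$, $B'$, $B''$ with weights $102$, $81$, $93$, so that $\chi$ has weight $510$. Put $d=510k-93$, and let $\CC^*$ act on $V\oplus R$ by
$$
\tau\cdot(x,P)=(\rho(\tau)x,\ \tau^d\rho(\tau)P).
$$
We call the weights of this action \emph{charges}. The function $W_f$ has charge $d$. The charges on $V$ are $21$ and $9$, and those on $R_3$ are positive. On $R_0$, the two copies of $B''$ have charge $0$ and the two copies of $B'$ have charge $-12$. Since
$$
204+81+12\cdot324-8\cdot510=93=81+658\cdot324-418\cdot510,
$$
the charges on $R_1$ and $R_2$ are nonnegative. Up to characters, their parts of charge zero are
$$
R_1^0=\textstyle\bigwedge^2A\otimes B'\cong\CC^{40},\qquad R_2^0=B'\cong\CC^4.
$$
Put $R^0=R_1^0\oplus R_2^0$, with points $s=(y,z)$. Let $R^+\subset R_1\oplus R_2\oplus R_3$ be the part of positive charge.

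Fix $P_0\in R_0$ given by a basis of $B''$. Its stabilizer in $G$ is $L\ltimes J$. Here $J=\Hom(B',B'')$ is unipotent, and
$$
L=\{(g,h')\in\GL(A)\times\GL(B')\ |\ \det h'=(\det g)^{1-2k}\}
$$
acts on $B''$ by $\chi^k$. The group $L$ is connected of dimension $40$. It is generated by $\SL(A)\times\SL(B')$ and the scalars $(\tau^4,\tau^{5-10k})$. These scalars act on $R_1^0$ and $R_2^0$ with weights $-3(170k-31)$ and $-155(170k-31)$. Thus $L$ contains elements acting on $R^0$ by
\begin{equation}\label{eq:weights}
(y,z)\mapsto(\tau^3y,\tau^{155}z),\qquad\tau\in\CC^*.
\end{equation}

The group $\SL(A)\times\SL(B')$ has an open orbit in $\PP(\bigwedge^2A\otimes B')$. The image in $\mathrm{PGL}(B')$ of the stabilizer of a point of this orbit is $\mathfrak S_5$, permuting five points in general position \cite{SK,WY}. So $L$ has an open orbit in $R_1^0$. Fix a point $y_0$ of it, and let $\Gamma\subset L$ be its stabilizer, a finite group.

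\begin{lemma}\label{lem:gamma}
The action of $\Gamma$ on $R_2^0=\CC^4$ satisfies the hypotheses of Lemma \ref{lem:hormander}.
\end{lemma}
\begin{proof}
A primitive cube root of unity $\tau$ in \eqref{eq:weights} gives a nontrivial scalar. The group $\Gamma$ acts on $\PP^3$ through the standard representation of $\mathfrak S_5$. An orbit with at most four points would be fixed pointwise by $\mathfrak A_5$, but this representation is irreducible for $\mathfrak A_5$.
\end{proof}

Let $S=\{(y,z)\in R^0\ |\ z\neq0\}$, and consider
$$
\Aff=\big(V\times\{P_0\}\times S\times R^+\big)/J\longrightarrow S.
$$
The functions $W_f$ and the actions of $\CC^*$ and $L$ descend to $\Aff$.

\begin{lemma}\label{lem:bundle}
Locally on $S$, we have $\Aff\cong S\times\CC^{e+1}$, where $e=\nu-4$, with positive charges adding up to $rd$. There is a nowhere vanishing relative volume form $\Omega$ such that $l^*\Omega=\det(l|R^0)^{-1}\Omega$ for $l\in L$.
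\end{lemma}
\begin{proof}
The Lie algebra of $J$ raises charges by $12$. So $u\in J$ fixes $s$, and translates the part of $R^+$ of charge $12$ by the infinitesimal action $u\cdot s$. The map $u\mapsto u\cdot s$ is injective. Indeed, let $\delta$ span $\bigwedge^4B'$. The component of $u\cdot(z\otimes\delta^{658})$ in $B'\otimes\Sym^{658}(\bigwedge^4B)$ is $658\,z\otimes\delta^{657}(u\cdot\delta)$, which is nonzero for $u\ne0$. Choosing a complement to the image of this map, locally on $S$, gives a linear slice for $J$. It has dimension
$$
30N+(r-12-44)-8=\nu-3 .
$$

Since $\det(V\oplus R)$ is trivial, the charges on $V\oplus R$ add up to $rd$. In passing to the slice we remove some charges equal to $0$, eight equal to $-12$, and eight equal to $12$. The sum is unchanged.

Let $\Omega$ be the contraction of a constant volume form on $V\oplus R^+$ with a generator of $\det\operatorname{Lie}J$. As an $L$-module, $R_0$ is the sum of a trivial module and $(\operatorname{Lie}J)^*$. Hence $\det(V\oplus R^+)\otimes(\det\operatorname{Lie}J)^{-1}=(\det R^0)^{-1}$, as required.
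\end{proof}

\subsection{Disintegration of the Calabi--Yau Volume}
Let $\cT$ be the simple summand of the variation $H^n(D_f,\QQ)$ which contains $H^{n,0}$. The other summands have level less than $n$.

\begin{prop}\label{prop:measure}
Assume that $\cT$ is not constant. There are a dense open subset $\Lambda^\circ\subset\Lambda$, a nowhere vanishing algebraic section $\omega$ of $F^n\cT$ on $\Lambda^\circ$, a polarized variation $\cV$ on an open subset of $\CC^4\times\Lambda^\circ$ which surjects onto $\Lambda^\circ$, and an algebraic section $\eta$ of $\cV$, with the following properties.
\begin{enumerate}
\item The level of $\cV$ is $n-4$, and $\eta$ is a nowhere vanishing generator of its top piece.
\item For $f\in\Lambda^\circ$, the measure $\mu_f=\|\eta(\cdot,f)\|^2\lambda$ has total mass $\|\omega(f)\|^2$.
\item For $f\in\Lambda^\circ$, the measure $\mu_f$ is admissible for $\Gamma$.
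\end{enumerate}
\end{prop}
\begin{proof}
We shrink open sets freely, and pull objects on $\check\PP=\PP(\Lambda)$ back to $\Lambda\setminus\{0\}$. Identify $Y=\CC^4\setminus\{0\}$ with the subset $\{y=y_0\}$ of $S$. Let $\Aff_Y^\circ$ be the part of $\Aff$ over $Y$ on which the $W_f$ do not all vanish. These functions define a morphism
$$
j\colon\Aff_Y^\circ/\CC^*\longrightarrow Y\times\bP\subset Y\times\PP.
$$
A general point of $V\oplus R$ can be moved by $G$ so that its $R_0$-component is $P_0$, and then by $L$ so that $y=y_0$. Hence the source of $j$ dominates $\bP$. Both have dimension $\nu$. Let $\Sigma\subset\PP^4\times\PP$ be the closure of the image of $j$. Then $j$ is generically finite onto $\Sigma$, and $\Sigma$ is generically finite onto $\bP$. A general fiber $\Sigma_z$ has dimension $e$ and dominates $M$. Put $\cK=\IC_\Sigma$, and let $\cK'$ be the simple Hodge module on $\PP^4\times\check\PP$ given by (H3).

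\smallskip
\emph{Step 1: $\cK'$ has full support.} Take a general point of a general $\Sigma_z$. Choose coordinates $x_1,x_2,\ldots$ on $M$ centered at its image, and trivialize $E$ so that the point has fiber coordinates $(1:p_1:\ldots:p_{r-1})$ with all $p_m=0$. After renumbering, the $x_m$ together with $p_1,\ldots,p_c$ are coordinates on $\Sigma_z$, where $c=r-5<\dim M$. Since $\Lambda$ generates $3$-jets, there is $f_0\in\Lambda$ with $3$-jet
$$
\Big(x_{c+1}^3+\sum_{m>c+1}x_m^2,\ x_1,\ldots,x_c,\ 0,\ldots,0\Big).
$$
Up to terms of order four, the equation of $\Sigma_z\cap H_{f_0}$ is then
$$
\sum_{m\le c}p_mx_m+x_{c+1}^3+\sum_{m>c+1}x_m^2,
$$
an $A_2$ singularity. In every dimension, the Milnor lattice of $A_2$ is nondegenerate and has nontrivial monodromy. For general $f$ near $f_0$, the Milnor fiber lies in the smooth locus of $\Sigma_z\cap H_f$, so the lattice injects into $IH^{e-1}(\Sigma_z\cap H_f)$. This group therefore has nontrivial monodromy in $f$. It is the general stalk of the degree zero part of $\Rad(\cK)$, and negligible summands have no monodromy in $f$. Thus $\cK'=\IC(\cV)$ for a variation $\cV$ of weight $e+1$ on a dense open subset of $\PP^4\times\check\PP$. Write $\cV_f$ for its restriction to the fiber over $f$.

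\smallskip
\emph{Step 2: $\cT(-r)$ is a summand of the variation $IH^4(\PP^4,\cV_f)$.} The map $\bP\setminus H_f\to M\setminus D_f$ is a bundle of affine spaces. So there is a Gysin sequence
$$
H^\nu(\bP\setminus H_f)\to H^n(D_f)(-r)\to H^{\nu+1}(M).
$$
As $\cT$ is simple and not constant, $\cT(-r)$ is a constituent of the first term. This term is the general stalk of the degree zero part of $\Phi(\QQ_\bP[\nu])$. Let $\pi$ denote projection along $\PP^4$. By the decomposition theorem, $\QQ_\bP[\nu]$ is a summand of $\pi_*\cK$. Hence $\cT(-r)$ occurs in degree zero in $\Phi(\pi_*\cK)=\pi_*\Phi(\cK)$. Negligible objects have constant direct images under $\pi$, so $\cT(-r)$ occurs in degree zero in the pure complex $\pi_*\cK'$. The general stalk there is $IH^4(\PP^4,\cV_f)$.

\smallskip
\emph{Step 3: the section $\eta$.} By Lemma \ref{lem:bundle}, we may apply Lemma \ref{lem:pole} to $\Aff\times\Lambda\to S\times\Lambda$ and the universal function $W$. Here $p=e-r+1=n+r-4$. The variation $\cH$ is $L$-equivariant and $L\cdot Y$ is dense in $S$, so $\cH$ can be restricted to a dense open subset of $Y\times\Lambda$. By smooth base change, this restriction is the general stalk of the degree zero part of $\Phi(j_*\QQ[\nu])$. Since $j$ is generically finite, $\cK|_{Y\times\PP}$ is a constituent of the degree zero part of $j_*\QQ[\nu]$. By (H3), $\cV$ is a constituent of $\cH|_{Y\times\Lambda}$. Thus $F^{p+1}\cV=0$, and $F^p\cV$ has rank at most one.

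A local generator $\omega$ of $F^n\cT$ lies in $F^{p+4}$ of $\cT(-r)$. By Step 2 and (H2), it corresponds to a square integrable form $\eta\,dz_1\wedge\ldots\wedge dz_4$, where $\eta$ is a nonzero algebraic section of $F^p\cV$. So $\cV$ has level $2p-(e+1)=n-4$. The intersection pairing on $IH^4(\PP^4,\cV_f)$ is flat in $f$, so the $L^2$ norm of this form is a constant multiple of $\|\omega\|$. Rescaling $\eta$, we get (1) and (2).

\smallskip
\emph{Step 4: admissibility.} We now know that $F^p\cH\ne0$. By Lemma \ref{lem:pole}, $\varphi=-\log\|\xi\|^2$ is plurisubharmonic on $S\times\Lambda$. It extends to $R^0\times\Lambda$, since $R^0\setminus S$ has codimension four. The group $L$ acts on the constituent in which the norm is taken. Being connected, it preserves the rational polarization. By Lemma \ref{lem:bundle},
$$
\varphi(ls,f)=\varphi(s,f)+\log|\det(l|R^0)|^2,\qquad l\in L.
$$
Fix a general $f$ and put $\psi(z)=\varphi((y_0,z),f)$. This function is plurisubharmonic and $\Gamma$-invariant. The map \eqref{eq:weights} has determinant $\tau^{3\cdot40+155\cdot4}=\tau^{740}$. For $|z|\ge1$ and $\tau=|z|^{1/155}$ we obtain
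$$
\psi(z)=\varphi\big((\tau^{-3}y_0,z/|z|),f\big)+\tfrac{740}{155}\log|z|^2.
$$
The first term is bounded above, because its argument stays in a compact set. So \eqref{eq:growth} holds with $\kappa=740/155<5$.

Over $Y\times\Lambda$, both $\eta$ and $\xi$ generically span the top piece of $\cV$. Hence $\mu_f=|g|^2e^{-\psi}\lambda$ for a nonzero rational function $g(z)$. This measure is finite, so $|g|^2(1+|z|^2)^{-\kappa}$ is integrable on $\CC^4$. It follows that $g$ has no poles and has degree less than $\kappa-4<1$. Thus $g$ is constant, which proves (3).
\end{proof}

\section{The First Main Theorem}\label{sec:main}
In view of Proposition \ref{prop:basic}, the first main theorem amounts to the following.

\begin{thm}[First Main Theorem]\label{thm:main}
The Calabi--Yau manifold $D$ has no maximal degeneration.
\end{thm}
\begin{proof}
Suppose that it has one. By Remark \ref{rem:hilb} and Lemma \ref{lem:arc}, every dense open subset of $\Lambda$ then contains an arc along which $H^n(D_f)$ has a Jordan block of size $n+1$. By (H1), this block lies in $\cT$. In particular $\cT$ is not constant, and Proposition \ref{prop:measure} applies. Take such an arc $f(t)$ in $\Lambda^\circ$, and write $\mu_t=\mu_{f(t)}$. By (H1), there is $a'\in\QQ$ with
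\begin{equation}\label{eq:total}
\mu_t(\CC^4)=\|\omega(f(t))\|^2\asymp|t|^{2a'}\big|\log|t|\big|^n.
\end{equation}

Choose a projective birational morphism $\mathcal Y\to\PP^4\times C$ from a smooth variety, such that $z\mapsto[z]$ extends to a morphism $\mathcal Y\to\PP^3$. We may assume that there is a simple normal crossing divisor, containing the fiber over $0$, whose complement is an open subset of $\CC^4\times C$ on which $\cV$ and $\eta$ are defined. Near a point of the fiber over $0$, take adapted coordinates $u_0,\ldots,u_4$ with $|u_j|<1$ and
$$
t=u_0^{b_0}\cdots u_m^{b_m},\qquad b_j>0,\quad 0\le m\le4.
$$
The ratio of $dz_1\wedge\ldots\wedge dz_4\wedge dt/t$ to $\bigwedge_{j\le m}du_j/u_j\wedge\bigwedge_{j>m}du_j$ is a Laurent monomial times a unit. By (H1), in this chart we therefore have
$$
\mu_t=h\prod_{j=0}^4|u_j|^{2a_j}\ \prod_{j=1}^m\Big|\frac{du_j}{u_j}\Big|^2\prod_{j>m}|du_j|^2,
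\qquad h\lesssim\Big(1+\sum_j\big|\log|u_j|\big|\Big)^{n-4}.
$$
Each $a_j$ depends only on the corresponding divisor, and $h\gtrsim1$ near a general point of each divisor. Since $\mu_t$ is finite, $a_j>-1$ for $j>m$.

Let $a$ be the minimum of $a_j/b_j$ over all components of the fiber over $0$. A neighborhood of a general point of a component attaining this minimum has mass $\gtrsim|t|^{2a}$. Comparing with \eqref{eq:total}, we get $a'\le a$.

On the fiber over $t$ we have $\prod_{j\le m}|u_j|^{2a_j}\le|t|^{2a}$, and $|t|\le|u_j|<1$ for $j\le m$. Integrating, we see that the mass of the chart is
$$
\lesssim|t|^{2a}\big|\log|t|\big|^{\,n-4+m}.
$$
For $m\le3$ this is $o(\mu_t(\CC^4))$. There are only finitely many points with $m=4$, and the fiber over $0$ is compact. Hence the proportion of the mass of $\mu_t$ lying outside any given neighborhood of these points tends to zero.

Normalize $\mu_t$ to a probability measure and push it forward to $\PP^3$. Along some sequence $t\to0$, the images converge to a finitely supported measure. The measures $\mu_t$ are admissible, so this contradicts Lemmas \ref{lem:hormander} and \ref{lem:gamma}.
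\end{proof}

\section{Degenerations of the Fano Varieties}\label{sec:fano}
A log canonical Calabi--Yau pair has \emph{maximal intersection} if a dlt model of it has a zero-dimensional log canonical center. This does not depend on the model \cite{dFKX}. A toric variety with its toric boundary is an example.

\begin{defn}
A \emph{log Calabi--Yau degeneration} of $(X,D)$ consists of a normal variety $\cX$, flat and projective over $C$, and a reduced divisor $\cD$ without vertical components, such that:
\begin{itemize}
\item $K_\cX+\cD\sim0$;
\item for $t\ne0$, the fibers $X_t$ and $D_t$ are smooth deformations of $X$ and $D$;
\item $X_0$ is reduced, and its normalization, with the boundary given by adjunction from $(\cX,\cD+X_0)$, is log canonical.
\end{itemize}
It has \emph{maximal intersection} if some component of this normalization does.
\end{defn}

This includes the degenerations of $(X,D)$ to unions of toric varieties glued along toric strata which are used in \cite{GS}.

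\begin{thm}[Second Main Theorem]\label{thm:second}
The pair $(X,D)$ has no log Calabi--Yau degeneration of maximal intersection. In particular:
\begin{enumerate}
\item there is no $D_0\in|-K_X|$ such that $(X,D_0)$ is log canonical of maximal intersection;
\item there is no flat projective family over $C$ whose general fibers are smooth deformations of $X$ and whose special fiber is a normal toric variety.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $(\cX,\cD)$ is such a degeneration. By inversion of adjunction \cite{Kaw}, $(\cX,\cD+X_0)$ is log canonical. Let $(\cX',\Delta')$ be a dlt modification, and let $\cD'$ be the strict transform of $\cD$. All other components of $\Delta'$ lie over $0$. By hypothesis and adjunction, $(\cX',\Delta')$ has a zero-dimensional log canonical center. By \cite[Theorem 4.40]{Kol}, all minimal log canonical centers over $0$ have the same dimension. Hence $\cD'$ contains a zero-dimensional one. At this point $\cD'$ is smooth, and $n+1$ components of its special fiber meet transversally.

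Take the residue along $\cD'$ of a generator of $\cO(K_{\cX'}+\Delta')$, and divide it by $dt/t$. This gives holomorphic $n$-forms $\omega_t$ on $D_t$ with
$$
\int_{D_t}|\omega_t|^2\asymp\big|\log|t|\big|^n,
$$
see \cite{BJ}. Indeed, the lower bound comes from a neighborhood of the point just found, and the upper bound holds because the residue has at most logarithmic poles on a log resolution. By (H1), the family $D_t$ is a maximal degeneration. This contradicts Theorem \ref{thm:main}.

For (1), apply this to $\cX=X\times C$ and the pencil spanned by $D_0$ and $D$.

For (2), let $X_0$ be the toric fiber. It lies in the closure of $\Hilb_X$ for a suitable embedding. By Remark \ref{rem:hilb}, we may replace the family by one, $\cX\to C$, whose other fibers are smooth zero loci of $E'$. All fibers are normal and irreducible, so $\cX$ is normal. On the general fiber $-K$ is proportional to the polarization. Hence $-K_\cX$ is $\QQ$-Cartier and relatively ample. The toric variety $X_0$ is then klt, and so is $\cX$ by inversion of adjunction.

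The sheaf $\cO(-K_\cX)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}, so it restricts to $\cO(-K_{X_0})$. This restriction has no higher cohomology, by Kawamata--Viehweg vanishing. We may therefore choose a section of $\cO(-K_\cX)$ which cuts out the toric boundary on $X_0$ and a smooth divisor on some other fiber. After shrinking $C$, its divisor $\cD$ gives a log Calabi--Yau degeneration of maximal intersection, which is impossible.
\end{proof}

\begin{remark}
By (2), $X$ has no toric Landau--Ginzburg model. Our argument does not exclude a Laurent polynomial which has the correct constant terms series but does not come from a degeneration of $X$. The dimensions we obtain are very large, and the argument says nothing about Calabi--Yau threefolds of Picard rank one.
\end{remark}

\end{document}
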